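# Riesz potential estimates for parabolic and singular $p$-Laplace systems with measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove pointwise gradient bounds by the linear Riesz potential for the parabolic $p$-Laplace system with a vector-valued measure as datum, for all $p>2n/(n+1)$. The same proof gives the bound for the elliptic system for all $1<p<\infty$. Such bounds were known for scalar equations, and for elliptic systems with $p\ge2$. We also prove the corresponding criterion for gradient continuity, and the existence of solutions. The coefficient and the divergence-form datum need only have Dini mean oscillation in $x$ in the $L^1$ sense.

## 1. Introduction

Let $n\ge2$, $N\ge1$ and $A(\xi)=|\xi|^{p-2}\xi$ for $\xi\in\mathbb R^{N\times n}$. We study maps $u:\Omega\times I\to\mathbb R^N$ solving

$$\partial_tu-\operatorname{div}\big(a(x,t)A(Du)-F\big)=\mu. \tag{1.1}$$

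Here $\Omega\subset\mathbb R^n$ is open, $I$ is an open interval, $a$ is measurable with $\Lambda^{-1}\le a\le\Lambda$, $F\in L^{p'}_{\rm loc}$, and $\mu$ is an $\mathbb R^N$-valued Radon measure. The question is whether $Du$ is controlled pointwise by the Riesz potential of $|\mu|$, as it is for the heat equation.

### 1.1 Previous results

*Scalar equations.* The elliptic estimate is due to Mingione [M] for $p=2$, Duzaar–Mingione [DM] for $2-1/n<p<2$, and Kuusi–Mingione [KM2] for $p>2$. Dong–Zhu [DZ1] and Nguyen–Phuc [NP] treated the remaining $p>1$. The parabolic estimate, with Dini continuous coefficients, is due to Kuusi–Mingione [KM3, KM4] for $p>2-1/(n+1)$ and to Dong–Zhu [DZ2] for $p>2n/(n+1)$. These proofs test the difference of two equations with a truncation of the difference of the solutions. For systems the resulting integrand has no sign.

*Elliptic systems.* Kuusi–Mingione [KM6] proved the gradient estimate for $p\ge2$. Chlebicka–Kim–Weidner [CKW] extended it to superquadratic Orlicz growth. For $p<2$ there are conditional results of $\varepsilon$-regularity type [BY].

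*Parabolic systems.* The available gradient estimates require $\mu$ to be a function with enough integrability. They include boundedness and continuity of $Du$ for $\mu\in L^{n+2,1}$ [KM1, KM5] and Calderón–Zygmund estimates [ABDM]. To my knowledge, no pointwise Riesz potential bound was known for any $p\ne2$.

*Mean oscillation.* For linear equations, Dong–Kim [DK] showed that a Dini condition on the $L^1$ mean oscillation of the data gives $C^1$ regularity. For $p\neq2$, Hästö–Lee–Ok [HLO] and Lee–Ok [LO] require the $L^s$ mean oscillation of the coefficient for some $s>2$. For $p>2$, [LO] also requires the power $p'/2$ of the $L^{p'}$ mean oscillation of $F$ to be Dini. For constant coefficients, [BCDKS] uses the $L^{p'}$ mean oscillation of $F$.

### 1.2 Results

We treat two cases together, each with a fixed exponent $q$.

* **(P)** The parabolic case, with $p>\frac{2n}{n+1}$. Put $q=1$ if $p<2$, and $q=(p-1)\frac{n+1}n$ if $p\ge2$.
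* **(S)** The stationary case, with $1<p<\infty$. Here $I=\mathbb R$, and all solutions and data are independent of $t$, so $\mu=\mu_0\otimes dt$. Put $q=(p-1)\frac{n+1}n$.

Write $\bar p=\max\{p,2\}$ and $\beta=\min\{1,p-1\}$. Let $\langle f\rangle_K$ be the mean of $f$ over $K$. Balls and cylinders are closed:

$$Q^\lambda_r(z_0)=B_r(x_0)\times[t_0-\lambda^{2-p}r^2,t_0],\qquad Q_r=Q_r^1,\qquad z_0=(x_0,t_0).$$

The Riesz potential is

$$\mathbf I^\mu(z_0,r)=\int_0^r\frac{|\mu|(Q_\rho(z_0))}{\rho^{n+1}}\frac{d\rho}\rho .$$

In case (S) it equals the elliptic potential $\int_0^r|\mu_0|(B_\rho(x_0))\rho^{-n}\,d\rho$.

A *weak solution* is a distributional solution of (1.1) with $u,Du\in L^p_{\rm loc}$ and $u\in L^q_{\rm loc}$. A *SOLA* (solution obtained as a limit of approximations) is a pair $(u,Du)$ for which there are weak solutions $u_k$, with data $a,F,\mu_k$, such that:

* $u_k\to u$ in $L^q_{\rm loc}$ and $A(Du_k)\to A(Du)$ in $L^1_{\rm loc}$;
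* $\mu_k\to\mu$ in distributions, and $\limsup_k|\mu_k|(Q)\le|\mu|(Q)$ for all closed cylinders $Q\subset\Omega\times I$.

Every weak solution is a SOLA. For $p\ge2$, $Du$ is the distributional gradient of $u$. For small $p$ it need not be locally integrable.

We call $z_0$ a *Lebesgue point* if $\langle|A(Du)-A(\xi)|\rangle_{Q_\rho(z_0)}\to0$ as $\rho\to0$ for some $\xi$, and then we set $Du(z_0)=\xi$. This agrees with $Du$ almost everywhere.

With $f_\rho(t)=\langle f(\cdot,t)\rangle_{B_\rho(x_0)}$, define

$$\mathcal D^\lambda(z_0,\rho)=\frac{|\mu|(Q_\rho^\lambda(z_0))}{\lambda\rho^{n+1}}+\Big\langle|a-a_\rho|+\frac{|F-F_\rho|}{\lambda^{p-1}}+\frac{|F-F_\rho|^{p'}}{\lambda^p}\Big\rangle_{Q_\rho^\lambda(z_0)} .$$

**Theorem 1.** *Assume (P) or (S). There is $\delta=\delta(n,N,p,\Lambda)>0$ with the following property. Let $u$ be a SOLA, let $\lambda>0$ and $Q_r^\lambda(z_0)\subset\Omega\times I$, and suppose that*

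$$\int_0^r\mathcal D^\lambda(z_0,\rho)\,\frac{d\rho}\rho\le\delta .$$

*Suppose also that one of the following holds:*

1. *$\langle|u-b|^q\rangle_{Q_r^\lambda(z_0)}\le(\delta\lambda r)^q$ for some $b\in\mathbb R^N$;*
2. *$Du$ is the distributional gradient of $u\in L^1_{\rm loc}$, and $\langle|Du|^{\bar p-1}\rangle_{Q_r^\lambda(z_0)}\le(\delta\lambda)^{\bar p-1}$.*

*Then $z_0$ is a Lebesgue point and $|Du(z_0)|\le\lambda$.*

We say that $f$ is DMO if $\int_0\omega_f(\rho)\,d\rho/\rho<\infty$, where

$$\omega_f(\rho)=\operatorname*{ess\,sup}_{t}\ \sup_{B_\rho(x_0)\subset\Omega}\big\langle|f(\cdot,t)-f_\rho(t)|\big\rangle_{B_\rho(x_0)} .$$

No regularity in time is involved.

**Corollary 2.** *Let $u$ be a SOLA, $F=0$, and let $a$ be DMO. There are $C=C(n,N,p,\Lambda)$ and $R_0=R_0(n,N,p,\Lambda,\omega_a)>0$ such that the following hold whenever $Q_r=Q_r(z_0)\subset\Omega\times I$, $r\le R_0$, $\mathbf I^\mu(z_0,r)<\infty$ and $b\in\mathbb R^N$.*

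*(a) In case (P) with $p\ge2$,*
$$|Du(z_0)|\le C\,\mathbf I^\mu(z_0,r)+C\big\langle(1+|Du|)^{p-1}\big\rangle_{Q_r}.$$

*(b) In case (P) with $p<2$,*
$$|Du(z_0)|\le C\Big(1+\mathbf I^\mu(z_0,r)+r^{-1}\langle|u-b|\rangle_{Q_r}\Big)^{d},\qquad d=\frac2{(n+1)p-2n}.$$

*(c) In case (S), for every $1<p<\infty$,*
$$|Du(x_0)|\le C\,\mathbf I^\mu(x_0,r)^{1/(p-1)}+Cr^{-1}\langle|u-b|^q\rangle_{B_r(x_0)}^{1/q}.$$

*If $a$ does not depend on $x$, then $R_0=\infty$.*

**Theorem 3.** *Assume (P) or (S). Let $u$ be a SOLA, let $a$ and $F$ be DMO, and let $F$ be locally bounded. If $\mathbf I^\mu(\cdot,r)\to0$ locally uniformly as $r\to0$, then $Du$ is continuous. This applies in particular to $\mu\in L^{n+2,1}_{\rm loc}$ in case (P) and to $\mu_0\in L^{n,1}_{\rm loc}$ in case (S).*

**Theorem 4.** *Let $\Omega$ be bounded, $F=0$, and let $a$ be merely measurable. In case (P), let $I=(0,T)$, let $\mu$ be finite, and let $u_k$ solve (1.1) with mollified data $\mu_k$ and zero initial and boundary values. Then a subsequence converges to a SOLA. The same holds in case (S) for the Dirichlet problem with finite $\mu_0$.*

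The new points are:

* the estimates for parabolic systems, in the whole range of $p$ known for scalar equations;
* the estimate for elliptic systems with $1<p<2$;
* the use of the $L^1$ mean oscillation for $p\ne2$. For the operator in (1.1), this improves the conditions of [HLO, LO] even when $N=1$, $\mu=0$ and the problem is stationary.

No estimate like (b) can hold for $p<2n/(n+1)$; see Section 7. We do not treat the endpoint $p=2n/(n+1)$.

### 1.3 The method

We follow the two-level scheme of Lee–Ok [LO], which builds on [HLO] and on the exit-time arguments of Kuusi–Mingione. While the gradient is small, a crude perturbation estimate is enough. Once the gradient is nondegenerate, one proves an $L^1$ estimate that is *linear* in the mean oscillation of the data, and this can be summed over scales.

The comparison estimates of [LO] are not available for vector measures. We replace them by two observations.

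First, we truncate $u$ itself, at a level above the size of its affine approximation $\ell$. Radial test functions of $u$ do have a sign, as exploited in [DHM, KM6]. One De Giorgi step, in the style of [KiM], shows that the truncation error is linear in the data and superlinear in the excess.

Second, the truncated map minus $\ell$ is bounded, so it can be tested against a measure. Its energy is therefore linear in $|\mu|$ and in the $L^1$ oscillation of $a$ and $F$. When $D\ell\neq0$, this energy bounds the $L^1$ norm of the linearization error.

## 2. Preliminaries

Constants depend on $n,N,p,\Lambda$ unless stated otherwise. An equation on a cylinder is understood in its interior.

**Scaling.** The map $u(x_0+rx,t_0+\lambda^{2-p}r^2t)/(\lambda r)$ solves a system of the form (1.1). Its quantity $\mathcal D^1(0,\rho)$ equals the original $\mathcal D^\lambda(z_0,r\rho)$. We therefore work at $z_0=0$ with $\lambda=1$, and write

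$$\mathcal D(\rho)=\mathcal D^1(0,\rho),\qquad \mathcal P(r)=\int_0^r\mathcal D(\rho)\frac{d\rho}\rho .$$

Since $\mathcal D(r)\le C\mathcal D(\rho)$ for $r\le\rho\le2r$,

$$\sum_{j\ge0}\mathcal D(r_j)\le C\,\mathcal P(2r_0)\quad\text{whenever } r_{j+1}\le r_j/2. \tag{2.1}$$

**The excess.** Let $\Psi(s)=s$ for $0\le s\le1$ and $\Psi(s)=s^q$ for $s\ge1$. This function is increasing and comparable to $s$ on bounded intervals. It satisfies $\Psi(s+s')\le C\Psi(s)+C\Psi(s')$ and $\Psi(Ls)\le C(L)\Psi(s)$. For an affine map $\ell$ of $x$ alone, put

$$E(r,\ell)=\big\langle\Psi(|u-\ell|/r)\big\rangle_{Q_r}.$$

**Sobolev inequalities.** If $s,m\ge1$ and $f$ vanishes on the lateral boundary of a cylinder, then [DB, Proposition I.3.1]

$$\iint|f|^{s(n+m)/n}\le C\iint|Df|^s\ \Big(\operatorname*{ess\,sup}_t\int|f|^m\Big)^{s/n}. \tag{2.2}$$

For $f\in W^{1,p}_0(B_1)$, the usual Sobolev inequality gives

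$$\int|f|^{p(1+p/n)}\le C\Big(\int|Df|^p\Big)^{1+p/n}. \tag{2.3}$$

**The homogeneous system.** We use one nonlinear regularity theorem. It goes back to DiBenedetto–Friedman [DF]. The form below, valid for all $p>1$, is contained in [BDGLS, Theorem 1.1].

**Theorem R.** *Let $a_\infty(t)\in[\Lambda^{-1},\Lambda]$ be measurable. Let $v$ solve $\partial_tv=\operatorname{div}(a_\infty A(Dv))$ in $Q_{2/5}$, with $|v|\le5$ and $Dv\in L^p(Q_{2/5})$. Then on $Q_{1/4}$,*
$$|Dv|\le C,\qquad|Dv(x,t)-Dv(y,s)|\le C\big(|x-y|+|t-s|^{1/2}\big)^\alpha,$$
*where $C$ and $\alpha\in(0,1)$ depend only on $n,N,p,\Lambda$.*

As usual, such a $v$ has a representative that is continuous in time with values in $L^2_{\rm loc}$, as required in [BDGLS].

**Lemma 5 (chain rule).** *Let $v,Dv\in L^p_{\rm loc}$ and $Z\in L^{p'}_{\rm loc}$, and suppose that $\partial_tv-\operatorname{div}Z=\nu$ is a Radon measure. If $S\in C^2$ has bounded first and second derivatives, then*

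$$\partial_tS(v)-\operatorname{div}(DS(v)Z)+D^2S(v)[Z,Dv]=\nu_S,\qquad|\nu_S|\le\|DS\|_\infty|\nu|,$$

*where $D^2S[Z,Dv]=\sum_{i,j,l}\partial_{ij}S\,Z^i_l\,\partial_lv^j$.*

*Proof.* Mollify the equation in space and time and multiply by $DS(v_h)$, where $v_h$ is the mollification of $v$. We have $v_h\to v$ and $Dv_h\to Dv$ in $L^p_{\rm loc}$, and $Z_h\to Z$ in $L^{p'}_{\rm loc}$. Hence the left side converges in distributions. The right side is bounded by $\|DS\|_\infty$ times the mollification of $|\nu|$. ∎

If $v$ is bounded, only the values of $S$ on a ball matter. Suppose that $S$ is scalar, and that $\zeta\in C^1$ takes values in $[0,1]$ and vanishes near the bottom and the side of $Q_R$. Then Lemma 5 gives, for almost every $\tau$,

$$\int (\zeta S(v))(\cdot,\tau)+\iint_{t<\tau}\zeta\,D^2S(v)[Z,Dv]\le\iint_{t<\tau}\big(|S(v)||\partial_t\zeta|+|DS(v)||Z||D\zeta|\big)+\|DS\|_\infty|\nu|(Q_R). \tag{2.4}$$

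We also use an elementary compactness fact.

**(C)** Suppose that $U_i$ is bounded in $L^\infty$ and that $\partial_tU_i=\operatorname{div}Z_i+\nu_i$, where $DU_i$ and $Z_i$ are bounded in $L^1$ and the $\nu_i$ have bounded mass. Then a subsequence of $U_i$ converges almost everywhere.

Indeed, for fixed $h$ the spatial mollifications of $U_i$ at scale $h$ are locally bounded in $BV$ of space-time. They differ from $U_i$ by $O(h)$ in $L^1_{\rm loc}$, uniformly in $i$.

## 3. Truncation

In this section $u$ is a weak solution near $Q_1$. Write $\mathcal D=\mathcal D(1)$ and $\bar a(t)=a_1(t)$. Subtracting $F_1(t)$ from $F$ does not change the system, so we may assume

$$|\mu|(Q_1)+\iint_{Q_1}\big(|a-\bar a|+|F|+|F|^{p'}\big)\le C\mathcal D .$$

Fix $0<\gamma<\beta$ so small that

$$(1+\gamma)(p-1)<q<q_*:=\begin{cases}p-1-\gamma+p/n&\text{in case (P)},\\ (p-1-\gamma)(1+p/n)&\text{in case (S)}.\end{cases} \tag{3.1}$$

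This is the only place where $p>2n/(n+1)$ enters the estimates. Put $\sigma=(p-1-\gamma)/p\in(0,1)$ and

$$T(r,k)=\iint_{Q_r\cap\{|u|>k\}}|u|^q .$$

**Lemma 6.** *Let $\frac12\le r<R\le1$ and $2\le k<k'\le4$. Write $\lesssim$ for an inequality up to a factor $C[(R-r)(k'-k)]^{-C}$. Then*

$$\iint_{Q_r\cap\{|u|>k'\}}\Big(\frac{|Du|^p}{|u|^{1+\gamma}}+|Du|^{p-1}\Big)\lesssim T(R,k)+\mathcal D, \tag{3.2}$$

$$T(r,k')\lesssim\big(T(R,k)+\mathcal D\big)^{1+p/n}. \tag{3.3}$$

*Proof.* Let $\phi(s)=(1-(k/s)^\gamma)_+^{p'}$ and $S(y)=\int_0^{|y|}\phi$. Then $S\in C^2$ and $|DS|=\phi\le1$. At $|y|=s$, the eigenvalues of $D^2S$ are $\phi(s)/s$ and $\phi'(s)=p'\gamma k^\gamma s^{-1-\gamma}\phi(s)^{1/p}$. Hence

$$\gamma\,\phi(s)s^{-1-\gamma}\,\mathrm{Id}\le D^2S\le C\phi(s)^{1/p}s^{-1}\,\mathrm{Id}.$$

Put $e=\phi(|u|)|u|^{-1-\gamma}|Du|^p$. Let $\eta$ be a standard cutoff for $Q_R$ that equals $1$ on $Q_r$. In case (S), take $\eta$ independent of time and use the stationary form of Lemma 5, which has no time terms. Since $1+\gamma\le p$,

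$$D^2S(u)[aA(Du)-F,Du]\ge\gamma\Lambda^{-1}e-C|F|e^{1/p}.$$

Moreover,

$$|DS(u)||A(Du)||D\eta^p|\le p\,(\eta^pe)^{1/p'}|u|^{(1+\gamma)/p'}|D\eta|\,\mathbf 1_{\{|u|>k\}}.$$

On $\{|u|>k\}$ we have $|u|^{(1+\gamma)(p-1)}\le|u|^q$. In case (P) we also have $S(u)\le|u|^q\mathbf 1_{\{|u|>k\}}$, because $q\ge1$. Thus (2.4) with $\zeta=\eta^p$ and Young's inequality give

$$\operatorname*{ess\,sup}_t\int\eta^pS(u)+\iint\eta^pe\lesssim T(R,k)+\mathcal D, \tag{3.4}$$

with the first term omitted in case (S).

On $\{|u|\ge(k+k')/2\}$ we have $1\lesssim\phi(|u|)$ and $|u|\lesssim S(u)$. So (3.2) follows from (3.4) and the inequality

$$|Du|^{p-1}\le|Du|^p|u|^{-1-\gamma}+|u|^{(1+\gamma)(p-1)}.$$

Next let $\chi$ be $0$ on $[0,(k+k')/2]$, $1$ on $[k',\infty)$, and affine in between. Put $f=\eta^p\chi(|u|)|u|^\sigma$. Then

$$|Df|^p\lesssim\eta^pe+|u|^q\mathbf 1_{\{|u|>k\}},\qquad f^{1/\sigma}\lesssim\eta^pS(u).$$

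Apply (2.2) with $s=p$ and $m=1/\sigma$ in case (P), or (2.3) in case (S). In both cases (3.4) yields

$$\iint_{Q_r\cap\{|u|>k'\}}|u|^{q_*}\lesssim(T(R,k)+\mathcal D)^{1+p/n}.$$

Since $q<q_*$, this proves (3.3). ∎

Now let $\ell(x)=\xi x$ with $|\xi|\le1$. Write $E=E(1,\ell)$, and assume that

$$X:=E+\mathcal D\le1 .$$

Fix a smooth map $\Pi:\mathbb R^N\to\mathbb R^N$ of the form $\Pi(y)=\chi_0(|y|)y$, where $0\le\chi_0\le1$, $\chi_0=1$ on $[0,4]$ and $\chi_0=0$ on $[5,\infty)$. Define

$$U=\Pi(u),\qquad w=U-\ell .$$

On $Q_1$ we have $\Pi(\ell)=\ell$, so $|w|\le C\min\{1,|u-\ell|\}$. Also $|u-\ell|\ge|u|/2>1$ where $|u|>2$. Therefore

$$|w|\le6,\qquad\iint_{Q_1}|w|\le CE,\qquad T(1,2)\le CE. \tag{3.5}$$

By Lemma 5,

$$\partial_tU-\operatorname{div}\big(aA(DU)-H\big)=\nu, \tag{3.6}$$

where

$$H=aA(DU)-D\Pi(u)\big(aA(Du)-F\big),\qquad \nu=\mu_\Pi-D^2\Pi(u)[aA(Du)-F,Du].$$

These terms satisfy

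$$|H|\le C|F|+C|Du|^{p-1}\mathbf 1_{\{4<|u|<5\}},\qquad|\nu|\le C|\mu|+C\big(|F|^{p'}+|Du|^p\mathbf 1_{\{4<|u|<5\}}\big)\,dx\,dt .$$

We collect all errors in

$$\mathcal R=|\nu|(Q_{1/2})+\iint_{Q_{1/2}}\Big(|H|+|H|^{p'}+|a-\bar a|+\Psi(|u-U|)+|A(Du)-A(DU)|\Big).$$

The last two integrands are together at most $C(|u|^q+|Du|^{p-1})\mathbf 1_{\{|u|>4\}}$. Using first (3.2), and then (3.3) and (3.5), we obtain

$$\mathcal R\le C\big(T(\tfrac34,3)+\mathcal D\big)\le C\big(X^{1+p/n}+\mathcal D\big). \tag{3.7}$$

Let $g(s)=(|\xi|+s)^{p-2}s$ and $G(s)=s\,g(s)$. We recall the standard inequalities

$$(A(\xi+M)-A(\xi)):M\ge c\,G(|M|),\qquad|A(\xi+M)-A(\xi)|\le Cg(|M|). \tag{3.8}$$

For $s\ge1$, $G(s)$ is comparable to $s^p$.

**Lemma 7.** *For $0<r<R\le\frac12$,*

$$\operatorname*{ess\,sup}_{-r^2<t<0}\int_{B_r}|w|^2+\iint_{Q_r}G(|Dw|)\le C(r,R)\Big(\iint_{Q_R}\big(|w|^2+G(|w|)\big)+\mathcal R\Big). \tag{3.9}$$

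*In particular, for $r=2/5$ the left side is at most $CX$.*

*Proof.* The field $\bar a(t)A(\xi)$ is divergence free. So (3.6) reads $\partial_tw-\operatorname{div}Z=\nu$, with

$$Z=a\big(A(\xi+Dw)-A(\xi)\big)-H_1,\qquad H_1=H-(a-\bar a)A(\xi).$$

Use (2.4) with $S(y)=|y|^2/2$ and $\zeta=\eta^{\bar p}$, where $\eta$ is a cutoff for $Q_R$ equal to $1$ on $Q_r$. Since $|w|\le6$, the measure term and the term $|w||H_1||D\zeta|$ contribute at most $C\mathcal R$. For $0<\tau<1$ we have

$$|H_1||Dw|\le\tau G(|Dw|)+C_\tau\big(|H_1|+|H_1|^{p'}\big),$$

$$\eta^{\bar p-1}g(|Dw|)\,|w|\le\tau\eta^{\bar p}G(|Dw|)+\tau^{1-\bar p}G(|w|).$$

For the first inequality, separate the cases $|Dw|\le1$ and $|Dw|>1$. The second is clear if $|w|\le\tau\eta|Dw|$. Otherwise it holds because $g$ is increasing and $g(Ls)\le L^{\bar p-1}g(s)$ for $L\ge1$. Taking $\tau$ small and using (3.8) gives (3.9).

The last assertion follows from (3.5), (3.7), and the bound $s^2+G(s)\le Cs$ on $[0,6]$. ∎

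## 4. The linear estimate at a nondegenerate slope

**Proposition 8.** *For each $\kappa\in(0,1]$ there are $\theta\in(0,\frac18]$, $\varepsilon_1\in(0,1)$ and $C_1\ge1$ with the following property. Let $u$ be a SOLA near $Q_1$, and suppose that*

$$\kappa\le|D\ell|\le1,\qquad E(1,\ell)+\mathcal D(1)<\varepsilon_1 .$$

*Then there is an affine $\ell'$ such that*

$$E(\theta,\ell')\le\tfrac12E(1,\ell)+C_1\mathcal D(1),\qquad|D\ell'-D\ell|\le C_1\big(E(1,\ell)+\mathcal D(1)\big).$$

*Moreover, $\langle|A(Du)-A(D\ell)|\rangle_{Q_\rho}\le\kappa$ for $\theta/4\le\rho\le1/4$.*

*Proof.* It suffices to treat weak solutions. Indeed, the approximations $u_k$ of a SOLA satisfy the hypotheses for large $k$. The resulting maps $\ell'_k$ have bounded slopes and bounded excess, so a subsequence converges. The conclusions then pass to the limit.

Subtracting a constant, we may assume $\ell=\xi x$. We use the notation of Section 3. In this proof constants may depend on $\kappa$. Since $|\xi|\ge\kappa$, $G(s)$ is comparable to $s^2$ on $[0,6]$.

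*Step 1: the energy is superlinear in the excess.* Separating the cases $|Dw|\le1$ and $|Dw|>1$, we see that

$$\big|D|w|^2\big|\le C\big(|w|^2+G(|Dw|)\big).$$

Apply (2.2) with $s=m=1$ to $|w|^2$ times a spatial cutoff. By Lemma 7,

$$\iint_{Q_{1/3}}|w|^{2+2/n}\le CX^{1+1/n}.$$

Hölder's inequality and (3.5) give

$$\iint_{Q_{1/3}}|w|^2\le\Big(\iint_{Q_{1/3}}|w|\Big)^{\frac2{n+2}}\Big(\iint_{Q_{1/3}}|w|^{2+2/n}\Big)^{\frac n{n+2}}\le CX^{1+\frac1{n+2}} .$$

Using (3.9) again, together with (3.7), we get

$$\mathcal R+\iint_{Q_{1/4}}G(|Dw|)\le CY,\qquad Y:=X^{1+\frac1{n+2}}+\mathcal D. \tag{4.1}$$

*Step 2: linearization.* The tensor $\mathcal A=DA(\xi)$ is symmetric, with eigenvalues $|\xi|^{p-2}$ and $(p-1)|\xi|^{p-2}$. For every matrix $M$,

$$|A(\xi+M)-A(\xi)-\mathcal AM|\le CG(|M|).$$

For $|M|\le\kappa/2$ this is Taylor's formula. For $|M|>\kappa/2$, each term on the left is at most $C|M|^p\le CG(|M|)$. We also have $|A(\xi+M)|\le C+CG(|M|)$. By (3.6),

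$$\partial_tw-\bar a(t)\operatorname{div}(\mathcal ADw)=\nu+\operatorname{div}H_2,$$

where

$$H_2=(a-\bar a)A(DU)+\bar a\big(A(DU)-A(\xi)-\mathcal ADw\big)-H .$$

Thus $|H_2|\le C\big(|a-\bar a|+G(|Dw|)+|H|\big)$, and (4.1) gives

$$|\nu|(Q_{1/4})+\|H_2\|_{L^1(Q_{1/4})}\le CY .$$

*Step 3: the linear system.* Let $\Gamma(x,s)=s^{-n/2}\Gamma(x/\sqrt s,1)$ be the fundamental matrix of $\partial_s-\operatorname{div}(\mathcal AD\,\cdot)$. By the Fourier transform, $\Gamma(\cdot,1)$ is a Schwartz function, uniformly for $\kappa\le|\xi|\le1$. Hence

$$\|\Gamma(\cdot,s)\|_{L^1}\le C,\qquad\|D\Gamma(\cdot,s)\|_{L^1}\le Cs^{-1/2}.$$

The bi-Lipschitz change of time $s=\int_0^t\bar a$ removes the factor $\bar a$. Let $w_1$ be the Duhamel integral with data $\nu$ and $\operatorname{div}H_2$, where $\nu$ and $H_2$ are first restricted to $Q_{1/4}$. Since $s^{-1/2}$ is integrable at $0$,

$$\|w_1\|_{L^1(Q_{1/4})}\le CY .$$

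The map $h=w-w_1$ solves the homogeneous linear system in $Q_{1/4}$, and $\|h\|_{L^1(Q_{1/4})}\le CX$. The interior estimates for constant-coefficient parabolic systems, applied in the variable $s$, give

$$|h|+|Dh|+|D^2h|+|\partial_th|\le CX\quad\text{on }Q_{1/8}.$$

Put $\ell_h(x)=h(0,0)+Dh(0,0)x$ and $\ell'=\ell+\ell_h$. Then $|D\ell'-D\ell|\le CX$, and $|h-\ell_h|\le C\theta^2X$ on $Q_\theta$ for every $\theta\le1/8$.

*Step 4: decay.* On $Q_{1/8}$ we have $|w_1|\le|w|+|h|\le C$, so $\Psi(|w_1|)\le C|w_1|$ there. From

$$u-\ell'=(u-U)+w_1+(h-\ell_h)$$

we obtain

$$E(\theta,\ell')\le C\theta X+C(\theta)\big(X^{1+\frac1{n+2}}+\mathcal D\big).$$

Choose $\theta$ with $C\theta\le\frac14$, and then $\varepsilon_1$ with $C(\theta)\varepsilon_1^{1/(n+2)}\le\frac14$. This proves the excess estimate.

Finally, $g\le C(G^{1/2}+G)$. So (3.8) and (4.1) give $\iint_{Q_{1/4}}|A(Du)-A(\xi)|\le CX^{1/2}$. Decreasing $\varepsilon_1$ gives the last assertion. ∎

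## 5. The crude estimate at an arbitrary slope

**Proposition 9.** *For each $\kappa\in(0,1]$ there is $\varepsilon_0\in(0,\frac12)$ such that, for every $\varepsilon>0$, there are $\vartheta\in(0,\frac18]$ and $\delta_0>0$ with the following property. Let $u$ be a SOLA near $Q_1$, and suppose that*

$$|D\ell|\le1,\qquad E(1,\ell)<\varepsilon_0,\qquad\mathcal D(1)<\delta_0 .$$

*Then there is an affine $\ell'$ with*

$$E(\vartheta,\ell')\le\varepsilon,\qquad|D\ell'-D\ell|\le\kappa .$$

*Moreover, $\langle|A(Du)-A(D\ell)|\rangle_{Q_\rho}\le\kappa$ for $\vartheta/4\le\rho\le1/4$.*

*Proof.* As before, it suffices to treat weak solutions and $\ell=\xi x$.

*Step 1: choice of constants.* Let $v$ be as in Theorem R, and put $\ell_v(x)=v(0,0)+Dv(0,0)x$. We claim that

$$|v-\ell_v|\le C\rho^{1+\alpha\beta}\quad\text{on }Q_\rho,\qquad\rho\le\tfrac14. \tag{5.1}$$

On each time slice of $Q_\rho$, the oscillation of $v-\ell_v$ is at most $C\rho^{1+\alpha}$. Let $\varphi_\rho$ be a standard mollifier supported in $B_\rho$. Testing the system and subtracting the constant $A(D\ell_v)$ from the flux gives

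$$\Big|\frac d{dt}\int(v-\ell_v)\varphi_\rho\Big|\le C\int|A(Dv)-A(D\ell_v)||D\varphi_\rho|\le C\rho^{\alpha\beta-1}.$$

Since $(v-\ell_v)(0,0)=0$, (5.1) follows.

By Theorem R and the Arzelà–Ascoli theorem, there is $\tau=\tau(\kappa)>0$ such that, for $|\xi|\le1$,

$$\iint_{Q_{1/4}}|v-\xi x|\le\tau\quad\Longrightarrow\quad|Dv-\xi|+|A(Dv)-A(\xi)|\le\kappa/2\ \text{ on }Q_{1/4}. \tag{5.2}$$

Choose $\varepsilon_0$ so that $C\varepsilon_0\le\tau$, with $C$ from (3.5). Step 2 imposes one more smallness condition on $\varepsilon_0$, which is independent of $\varepsilon$. Given $\varepsilon$, choose $\vartheta$ so that $C\vartheta^{\alpha\beta}<\varepsilon$, with $C$ from (5.4) below.

Suppose that no $\delta_0$ works. Then there are weak solutions $u_i$ and slopes $\xi_i\to\xi$, with $|\xi_i|\le1$, $E_i<\varepsilon_0$ and $\mathcal D_i\to0$, for which the conclusion fails. We attach the index $i$ to the objects of Section 3.

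*Step 2: the truncation errors vanish.* Put

$$y_j=\limsup_{i\to\infty}T_i\big(\tfrac34+2^{-j-2},\,3-2^{-j}\big).$$

By (3.5) and (3.3), $y_0\le C\varepsilon_0$ and $y_{j+1}\le C^{j+1}y_j^{1+p/n}$. If $\varepsilon_0$ is small, it follows that $y_j\to0$ [DB, Lemma I.4.1]. Hence $T_i(\frac34,3)\to0$, and $\mathcal R_i\to0$ by (3.7).

*Step 3: the limit.* By Lemma 7, $DU_i$ is bounded in $L^p(Q_{2/5})$. Using (C), we pass to a subsequence such that, on $Q_{2/5}$:

* $U_i\to v$ almost everywhere and in every $L^s$, $s<\infty$, with $|v|\le5$;
* $DU_i\rightharpoonup Dv$ in $L^p$, and $Z_i:=a_iA(DU_i)\rightharpoonup Z$ in $L^{p'}$;
* $\bar a_i\to a_\infty(t)$ weakly-$*$, and $a_i-\bar a_i\to0$ in every $L^s$, $s<\infty$.

By (3.6), $\partial_tv=\operatorname{div}Z$. Let $\zeta\ge0$ be smooth and compactly supported in the interior of $Q_{2/5}$. Apply Lemma 5 with $S=|y|^2/2$ to $U_i$ and to $v$. Since $\mathcal R_i\to0$,

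$$\lim_i\iint\zeta Z_i:DU_i=\iint\Big(\tfrac12|v|^2\partial_t\zeta-Z:(v\otimes D\zeta)\Big)=\iint\zeta Z:Dv .$$

Next, the sequence

$$a_iD(U_i-v)=D\big(\bar a_i(U_i-v)\big)+(a_i-\bar a_i)D(U_i-v)$$

is bounded in $L^p$ and tends to $0$ in distributions. So it tends to $0$ weakly in $L^p$. Combining these two facts,

$$\iint\zeta a_i\big(A(DU_i)-A(Dv)\big):(DU_i-Dv)\to0 .$$

By strict monotonicity, $DU_i\to Dv$ in measure. Hence $A(DU_i)\to A(Dv)$ in $L^1(Q_{2/5})$ and $Z=a_\infty A(Dv)$. Thus Theorem R applies to $v$. Since $\mathcal R_i\to0$,

$$\iint_{Q_{1/4}}\Big(\Psi(|u_i-v|)+|A(Du_i)-A(Dv)|\Big)\to0. \tag{5.3}$$

*Step 4: contradiction.* By (5.1) and (5.3),

$$\limsup_iE_i(\vartheta,\ell_v)\le C\big\langle\Psi(|v-\ell_v|/\vartheta)\big\rangle_{Q_\vartheta}\le C\vartheta^{\alpha\beta}<\varepsilon. \tag{5.4}$$

By (3.5), $\iint_{Q_{1/4}}|v-\xi x|\le\tau$. So (5.2) and (5.3) give the other two conclusions for large $i$, with $\ell'=\ell_v$. This is a contradiction. ∎

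## 6. Proofs of the estimates

**Lemma 10.** *For each $0<\kappa\le\kappa_0:=1/14$ there are positive numbers $\varepsilon(\kappa)<\varepsilon_0(\kappa)$, $\delta(\kappa)$ and $\theta_*(\kappa)$ with the following property. Let $u$ be a SOLA near $Q_{2r_0}$, and suppose that*

$$|D\ell_0|\le\tfrac12,\qquad E(r_0,\ell_0)\le\varepsilon(\kappa),\qquad\mathcal P(2r_0)\le\delta(\kappa).$$

*Then there are radii $r_j$ and affine maps $\ell_j$ with*

$$\theta_*\le r_{j+1}/r_j\le\tfrac18,\qquad E(r_j,\ell_j)\le\varepsilon(\kappa),\qquad|D\ell_j-D\ell_0|\le6\kappa .$$

*Moreover,*

$$\langle|A(Du)-A(D\ell_0)|\rangle_{Q_\rho}\le C\kappa^\beta\quad\text{for all }\rho\le r_0/4, \tag{6.1}$$

*where $C$ does not depend on $\kappa$.*

*Proof.* Take $\theta,\varepsilon_1,C_1,\varepsilon_0$ from Propositions 8 and 9. Fix

$$\varepsilon=\varepsilon(\kappa)<\min\{\varepsilon_0,\ \varepsilon_1/2,\ \kappa/(4C_1)\}.$$

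Let $\vartheta$ and $\delta_0$ correspond to this $\varepsilon$, and put $\theta_*=\min\{\theta,\vartheta\}$. By (2.1) we can choose $\delta(\kappa)$ so that

$$\sum_j\mathcal D(r_j)<\min\{\delta_0,\ \varepsilon/(2C_1)\}$$

for every sequence with $r_{j+1}\le r_j/8$. Write $\xi_j=D\ell_j$ and $E_j=E(r_j,\ell_j)$.

As long as $|\xi_j|<2\kappa$, apply Proposition 9 at scale $r_j$ and set $r_{j+1}=\vartheta r_j$. This gives $E_{j+1}\le\varepsilon$ and $|\xi_{j+1}-\xi_j|\le\kappa$.

Suppose there is a first index $m$ with $|\xi_m|\ge2\kappa$. Then $|\xi_m|\le\frac12$. From this index on, apply Proposition 8 and set $r_{j+1}=\theta r_j$. We check by induction that this is allowed. If it has been applied for $j=m,\dots,k$, then $E_{k+1}\le\frac12E_k+C_1\mathcal D(r_k)\le\varepsilon$, and

$$\sum_{j=m}^kE_j\le2E_m+2C_1\sum_j\mathcal D(r_j)\le3\varepsilon .$$

Hence $|\xi_{k+1}-\xi_m|\le4C_1\varepsilon\le\kappa$. So $\kappa\le|\xi_{k+1}|\le1$, and Proposition 8 applies again.

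If $m=0$, then $|\xi_j-\xi_0|\le\kappa$ for all $j$. Otherwise $|\xi_0|<2\kappa$ and $|\xi_j|\le4\kappa$ for all $j$. This proves the bound on the slopes.

Finally, both propositions give $\langle|A(Du)-A(\xi_j)|\rangle_{Q_\rho}\le\kappa$ for $r_{j+1}/4\le\rho\le r_j/4$. Since $A$ is $\beta$-Hölder on the unit ball, (6.1) follows. ∎

The next lemma reduces hypothesis 2 of Theorem 1 to hypothesis 1.

**Lemma 11.** *Let $u$ be a SOLA near $Q_1$ whose distributional gradient is $Du$. If $J:=\iint_{Q_1}|Du|^{\bar p-1}+\mathcal D(1)<1$, then $\iint_{Q_{1/2}}|u-b|^q\le CJ^\beta$ for some $b\in\mathbb R^N$.*

*Proof.* In case (S) with $p<2$ this is the Sobolev–Poincaré inequality, since $\beta<q<n/(n-1)$.

In the other cases, normalize $F$ as in Section 3. Let $\varphi$ be a standard mollifier supported in the interior of $B_1$, and let $b$ be the time average of $\int u\varphi\,dx$. By (1.1), the essential oscillation of $t\mapsto\int u\varphi\,dx$ is at most $CJ^\beta$. Poincaré's inequality on time slices gives

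$$\iint_{Q_1}|u-b|^{\bar p-1}\le CJ^\beta .$$

This settles the case $p<2$.

For $p\ge2$ we may assume by approximation that $u$ is a weak solution. Let $S(y)=(1+|y-b|^2)^{1/2}$, so that $0\le D^2S\le\mathrm{Id}$. Then

$$D^2S(u)[aA(Du)-F,Du]\ge-C|F|^{p'} .$$

This is clear where $|Du|^{p-1}\le|F|$. Elsewhere, the Cauchy–Schwarz inequality for $D^2S$ gives the lower bound $-C|Du|^{2-p}|F|^2\ge-C|F|^{p'}$.

Now (2.4) yields $\int_{B_{3/4}}|u-b|\,dx\le C$ for almost every $t\in(-\frac14,0)$. Apply (2.2), with $s=p-1$ and $m=1$, to $|u-b|$ times a spatial cutoff. ∎

**Proof of Theorem 1.** By scaling, let $z_0=0$ and $\lambda=r=1$. Under hypothesis 2, we have $\mathcal D(\frac12)\le C\delta$, and we apply Lemma 11 at scale $\frac12$. This gives hypothesis 1 on $Q_{1/4}$, with a constant that tends to $0$ with $\delta$. So it suffices to treat hypothesis 1.

For every $\tau>0$ we have $\Psi(s)\le\tau+C_\tau s^q$. Hence, if $\delta$ is small, Lemma 10 applies with $\kappa=\kappa_0$, $r_0=\frac12$ and $\ell_0=b$. It gives $r_j$ and $\ell_j$ with

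$$E(r_j,\ell_j)<\varepsilon_0(\kappa_0),\qquad|D\ell_j|\le6\kappa_0 .$$

Now let $0<\kappa\le\kappa_0$ be arbitrary. Take $\vartheta$ and $\delta_0$ from Proposition 9, with parameters $\kappa_0$ and $\varepsilon=\varepsilon(\kappa)$. Since $\mathcal P(s)\to0$ as $s\to0$, by (2.1) we can choose $s\le\frac12$ with

$$\mathcal P(2s)\le\delta(\kappa),\qquad\sup_{\rho\le s}\mathcal D(\rho)\le C\mathcal P(2s)<\delta_0 .$$

Pick $j$ with $\theta_*(\kappa_0)s\le r_j\le s$. Proposition 9 at scale $r_j$ gives an affine map with excess at most $\varepsilon(\kappa)$ on $Q_{\vartheta r_j}$. Its slope $\xi_\kappa$ satisfies $|\xi_\kappa|\le7\kappa_0=\frac12$. Apply Lemma 10 again, with parameter $\kappa$ and initial radius $\vartheta r_j$. We get

$$\langle|A(Du)-A(\xi_\kappa)|\rangle_{Q_\rho}\le C\kappa^\beta\quad\text{for all }\rho\le\rho_\kappa:=\vartheta\,\theta_*(\kappa_0)\,s/4. \tag{6.2}$$

It follows that $|A(\xi_\kappa)-A(\xi_{\kappa'})|\le C(\kappa^\beta+\kappa'^\beta)$. Since $A$ is a homeomorphism, $\xi_\kappa$ converges as $\kappa\to0$ to some $\xi$ with $|\xi|\le\frac12$. By (6.2), the origin is a Lebesgue point and $Du(0)=\xi$. ∎

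The radius $\rho_\kappa$ depends only on $\kappa$, the structural constants, and the rate at which $\mathcal P(s)\to0$. We use this in the proof of Theorem 3.

**Proof of Corollary 2.** Choose $R_0$ with $\int_0^{R_0}\omega_a\,d\rho/\rho\le\delta/2$. The coefficient then contributes at most $\delta/2$ to the integral in Theorem 1, for every $\lambda$. In each case let $\lambda$ be the right side of the claimed estimate, with $C$ large.

(a) Here $\lambda\ge1$ and $Q_\rho^\lambda\subset Q_\rho$. The measure contributes at most $\lambda^{-1}\mathbf I^\mu(z_0,r)$. Also

$$\lambda^{1-p}\langle|Du|^{p-1}\rangle_{Q_r^\lambda}\le\lambda^{-1}\langle|Du|^{p-1}\rangle_{Q_r}.$$

So Theorem 1 applies with hypothesis 2.

(b) Again $\lambda\ge1$. Put $\rho_\lambda=\lambda^{(p-2)/2}\rho$, so that $Q^\lambda_{\rho_\lambda}\subset Q_\rho$. The measure contributes at most $\lambda^{-1/d}\mathbf I^\mu(z_0,r)$ to the integral over $(0,r_\lambda)$. Also

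$$(\lambda r_\lambda)^{-1}\langle|u-b|\rangle_{Q^\lambda_{r_\lambda}}\le\lambda^{-1/d}r^{-1}\langle|u-b|\rangle_{Q_r}.$$

So Theorem 1 applies on $Q^\lambda_{r_\lambda}$ with hypothesis 1.

(c) The measure contributes exactly $\lambda^{1-p}\mathbf I^\mu(x_0,r)$, and hypothesis 1 holds. If the right side of (c) vanishes, use any $\lambda>0$. ∎

**Proof of Theorem 3.** Fix a compact set $K\subset\Omega\times I$. Since $F$ is locally bounded, for $\lambda\ge1$ the oscillation terms in $\mathcal D^\lambda$ are at most $\omega_a(\rho)+C_F\,\omega_F(\rho)$ near $K$. Choose $r$ so small that their integral over $(0,r)$ against $d\rho/\rho$ is at most $\delta/2$, that $\mathbf I^\mu(\cdot,r)\le1$ on $K$, and that the cylinders $Q_r(z)$, $z\in K$, lie in a compact subset of $\Omega\times I$.

The proof of Corollary 2 now gives one $\lambda\ge1$ and one radius for which the hypotheses of Theorem 1 hold at every $z\in K$. For this fixed $\lambda$ we have $Q^\lambda_\rho\subset Q_{L\rho}$ with $L=\max\{1,\lambda^{(2-p)/2}\}$. Hence $\int_0^s\mathcal D^\lambda(z,\rho)\,d\rho/\rho\to0$ as $s\to0$, uniformly on $K$.

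The radius in (6.2) can therefore be chosen independently of $z\in K$. So the continuous functions $z\mapsto\langle A(Du)\rangle_{Q^\lambda_\rho(z)}$ converge uniformly on $K$ to $A(Du(z))$. Thus $A(Du)$ is continuous, and so is $Du$.

For the last assertion, the Hardy–Littlewood rearrangement inequality gives, after localizing $\mu$,

$$\mathbf I^\mu(z,r)\le C\int_0^{|Q_r|}s^{1/(n+2)}\mu^{**}(s)\,\frac{ds}s .$$

This tends to $0$ if $\mu\in L^{n+2,1}$. Case (S) is the same with $n$ in place of $n+2$. ∎

## 7. Existence, and the range of $p$

**Proof of Theorem 4.** Mollification gives the required convergence of $\mu_k$, with bounded masses. We write the proof in case (P). In case (S), omit the time terms and use (2.3) in place of (2.2).

*A priori bounds.* These follow Boccardo–Gallouët [BG]. Test with $DS(u_k)$, where $S(y)=\int_0^{|y|}(1-(1+s)^{-\gamma})\,ds$. Since $|DS|\le1$ and $D^2S\ge\gamma(1+|y|)^{-1-\gamma}\mathrm{Id}$,

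$$\sup_t\int|u_k|+\iint\frac{|Du_k|^p}{(1+|u_k|)^{1+\gamma}}\le C. \tag{7.1}$$

Apply (2.2), with $s=p$ and $m=1/\sigma$, to $(1+|u_k|)^\sigma-1$. This bounds $u_k$ in $L^{q_*}$. For $0<s<p$, Young's inequality gives

$$|Du_k|^s\le\frac{|Du_k|^p}{(1+|u_k|)^{1+\gamma}}+(1+|u_k|)^{(1+\gamma)s/(p-s)} .$$

By (3.1), $Du_k$ is therefore bounded in $L^s$ for some $s>p-1$. By Vitali's theorem, it suffices to show that $u_k$ and $Du_k$ converge in measure along a subsequence.

*Convergence of $u_k$.* By Lemma 5 and (7.1), fact (C) applies to $L\,\Pi(u_k/L)$ for each $L\in\mathbb N$. A diagonal argument and the $L^{q_*}$ bound give convergence in measure.

*Convergence of $Du_k$.* Fix $L\ge1$ and a test function $\zeta\ge0$. Let $\chi\in C_c^\infty(\mathbb R^N)$ be nonnegative and equal to $1$ on $\{|y|\le L\}$. Let $\Theta$ be smooth and supported in $\{|y|<2\}$, with $\Theta(y)=|y|^2/2$ for $|y|\le1$. For $0<\tau\le1$, apply Lemma 5 to the pair $(u_k,u_l)$ and the function

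$$S(y,y')=\chi(y)\,\tau^2\,\Theta\big((y-y')/\tau\big).$$

We have $|S|+|DS|\le C\tau$. Every term of $D^2S$ in which a derivative falls on $\chi$ is also $O(\tau)$. The support of $S$ lies in a fixed set $\{|y|,|y'|\le L'\}$. Put

$$W=u_k-u_l,\qquad M_{kl}=(A(Du_k)-A(Du_l)):DW\ge0,$$

$$e_{kl}=(|Du_k|^p+|Du_l|^p)\mathbf 1_{\{|u_k|,|u_l|\le L'\}} .$$

By (7.1), $\iint e_{kl}\le C$. Testing with $\zeta$ gives

$$\iint_{\{|W|\le\tau,\ |u_k|\le L\}}\zeta M_{kl}\le C\tau+C\iint_{\{\tau<|W|\le2\tau\}}e_{kl},$$

with $C$ independent of $k,l,\tau$.

For $J\in\mathbb N$, the sets $\{2^{-j}<|W|\le2^{1-j}\}$ with $J<j\le2J$ are disjoint. On one of them the integral of $e_{kl}$ is at most $C/J$. Hence

$$\iint_{\{|W|\le4^{-J},\ |u_k|\le L\}}\zeta M_{kl}\le C/J\qquad\text{for all }k,l.$$

We know that $W\to0$ in measure and that $|\{|u_k|>L\}|\le CL^{-q}$. Let $k,l\to\infty$, then $J\to\infty$, and then $L\to\infty$. It follows that $M_{kl}\to0$ locally in measure. Since $Du_k$ is bounded in $L^s$ and $A$ is strictly monotone, $Du_k$ is Cauchy in measure. ∎

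**The range of $p$.** Let $1<p<2n/(n+1)$, $N=1$, $a=1$, $F=0$ and $\mu=0$. Solve the Cauchy problem with a nonzero, nonnegative datum in $C_c^\infty(\mathbb R^n)$. After a translation and a parabolic rescaling, we obtain a bounded solution $v$ on $\mathbb R^n\times(-2,1)$ with $\sup_t\|v(\cdot,t)\|_{L^1}<\infty$ and $Dv(0,0)\ne0$.

The maps $v_R(x,t)=R^{p/(2-p)}v(Rx,t)$ are again solutions. Since $p/(2-p)<n$,

$$\iint_{Q_1}|v_R|\le CR^{\frac p{2-p}-n}\to0,\qquad|Dv_R(0,0)|\to\infty\qquad\text{as }R\to\infty .$$

So in this range $|Du(z_0)|$ admits no bound in terms of $\mathbf I^\mu$ and the local $L^1$ norm of $u$.
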